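\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\li}{\mbox{\rm li}\,}
\newcommand{\Gal}{\mbox{\rm Gal}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\F}{{\bf F}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gP}{\mathfrak{P}}
\newcommand{\prf}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hbox{\rule[-2pt]{5pt}{11pt}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]

\begin{document}
\title{On the residual order of a point on an elliptic curve and the primitive point conjecture of Lang and Trotter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E$ be an elliptic curve without complex multiplication over a number field, and $P$ a point of infinite order. Lang and Trotter conjectured that $P$ generates the group of points of $E$ modulo infinitely many primes, unless splitting conditions forbid it. This has remained open even under the Generalized Riemann Hypothesis (GRH). We deduce it from GRH for all points on all but finitely many quadratic twists of $E$, and for all algebraic points of $E$ outside a finitely generated group, each taken over its normal closure. For points of large degree the primes have positive lower density. An explicit example is the point with $X=2^{1/29}$ on $Y^2+Y=X^3-X$. We also obtain the distribution of the residual order over residue classes, exactly for subgroups of rank at least $7$, and approximately for single points with many independent conjugates. Granting the proofs of GRH announced in December 2026, all the results are unconditional.
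\end{abstract}

\section{Our Results}
For an integer $a\geq2$ which is not a perfect power, Murata and Chinen \cite{MC}, continuing \cite{CM}, determined the density of the primes $p$ for which the order of $a$ modulo $p$ lies in a given class modulo $4$. Moree \cite{Mo} treated every modulus. Like Hooley's work \cite{Ho} on Artin's conjecture, these results rest on the fact that the residual index rarely has a large prime factor. That fact is deduced from GRH, by which we mean the Riemann Hypothesis for the Dedekind zeta functions of all number fields.

Proofs of GRH have now been announced \cite{OAI}, \cite{Liu}. We have not verified them, so we keep GRH as a stated hypothesis. They remove the last condition from the results above. They do not settle the same problem for elliptic curves, which is the subject of this paper.

Let $E$ be an elliptic curve over a number field $K$, and $\Gamma\subset E(K)$ a subgroup of positive rank. For a prime $\gp$ of good reduction, let $d_\Gamma(\gp)$ be the order of the image of $\Gamma$ in $E(\F_\gp)$, and $i_\Gamma(\gp)$ its index. When $\Gamma$ is generated by a point $P$, we write $P$ for $\Gamma$. We say that $P$ is {\it primitive} modulo $\gp$ if $i_P(\gp)=1$, and put
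$$N_P(x;K):=\sharp\bigl\{\gp\ ;\ N\gp\leq x,\ i_P(\gp)=1\bigr\}.$$
By the Chebotarev theorem, the primes for which $i_P(\gp)$ has no prime factor $\leq z$ have a density. Let $\delta_K(P)$ be its limit as $z\to\infty$. The conjecture of Lang and Trotter \cite{LT} asserts that
\begin{equation}\label{eq:LT}
N_P(x;K)=(\delta_K(P)+o(1))\,\li x.
\end{equation}
If $\delta_K(P)=0$, then $N_P(x;K)$ is bounded (see \cite{JPS}, or \S3). So the case of interest is $\delta_K(P)>0$.

For curves over $\Q$ with complex multiplication (CM), Gupta and Murty \cite{GM86} proved under GRH the analogue of (\ref{eq:LT}) for the primes that split in the CM field. Without CM, their method requires a subgroup of large rank in place of a point:

\begin{thm}[Gupta--Murty]\label{th:prev}
Assume GRH. Let $E/\Q$ have no CM, and let $\Gamma\subset E(\Q)$ be free of rank greater than $18$. Then the primes $p$ with $i_\Gamma(p)=1$ have the expected density.
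\end{thm}

Akbary, Ghioca and Murty \cite{AGM} showed that the index of a subgroup of rank greater than $10$ is rarely large, if Artin's holomorphy conjecture is also assumed. For a single point the conjecture has stayed open under GRH (see \cite{JPS}). As far as we know, no point on a curve without CM over a number field had been shown to be primitive modulo infinitely many primes, even conditionally on GRH.

We call a point $P\in E(K)$ of infinite order {\it exceptional over $K$} if
$$\delta_K(P)>0\qquad\mbox{and}\qquad N_P(x;K)=o(\li x).$$
Thus a non-exceptional point is primitive modulo infinitely many primes if and only if $\delta_K(P)>0$, and these primes then have positive upper density. The conjecture predicts that there are no exceptional points. Our first result concerns rational points. Here $\rho_\ell$ is the Galois representation on $E[\ell]$.

\begin{thm}\label{th:twist}
Assume GRH, and let $E/K$ have no CM.

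\noindent{\rm(I)} Only finitely many quadratic twists of $E$ over $K$ have a $K$-rational point that is exceptional over $K$.

\noindent{\rm(II)} The exceptional points of $E(K)$ lie in finitely many subgroups of rank at most $6$.

\noindent{\rm(III)} Suppose that $K=\Q$ and that $\rho_\ell$ is surjective for every prime $\ell$. Then $\delta_\Q(P)>0$ for every rational point $P$ of infinite order on every quadratic twist of $E$, and at most $24$ twists have an exceptional point.
\end{thm}

The hypothesis of (III) holds for almost all elliptic curves over $\Q$ \cite{Du}. The second result concerns algebraic points. Its first part applies to individual points and holds for all large $x$.

\begin{thm}\label{th:alg}
Assume GRH, and let $E/K$ have no CM.

\noindent{\rm(I)} There is a number $n_0=n_0(E/K)$ with the following property. Let $L/K$ be a finite Galois extension, and $P\in E(L)$ a point of infinite order with $[K(P):K]>n_0$. If $\delta_L(P)>0$, then
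$$N_P(x;L)\gg\frac{x}{\log x}\qquad(x\to\infty).$$

\noindent{\rm(II)} There is a finitely generated subgroup $\Delta\subset E(\bar K)$ such that no point $P\in E(\bar K)\setminus\Delta$ is exceptional over the normal closure of $K(P)/K$.
\end{thm}

We now turn to the question of Murata and Chinen. Fix a modulus $m$, and let $\Gamma\subset E(L)$ for a number field $L$. For $t\geq1$ and a class $a$ modulo $m$, put
$$Q_\Gamma(x;t,a):=\bigl\{\gp\ ;\ N\gp\leq x,\ i_\Gamma(\gp)=t,\ d_\Gamma(\gp)\equiv a\ ({\rm mod}\ m)\bigr\}.$$
The Chebotarev theorem predicts a density $\delta_\Gamma(t,a)$ for this set, defined in (\ref{eq:delta}) below. These densities add up to $1$. We measure the total error by
$$R_\Gamma(x):=\frac12\sum_{t\geq1}\ \sum_{a\bmod m}\left|\frac{\sharp Q_\Gamma(x;t,a)}{\pi_L(x)}-\delta_\Gamma(t,a)\right|,$$
where $\pi_L(x)$ counts the primes of $L$ of norm at most $x$. Up to $o(1)$, this bounds the error in the density in (\ref{eq:LT}), and also the error in the density of the primes with $d_\Gamma(\gp)\equiv a$ (mod $m$).

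\begin{thm}\label{th:dist}
Assume GRH, and let $E/K$ have no CM.

\noindent{\rm(I)} If $\Gamma\subset E(K)$ has rank at least $7$, then $R_\Gamma(x)\to0$.

\noindent{\rm(II)} Let $L/K$ be a finite Galois extension. If the conjugates of $P\in E(L)$ over $K$ generate a group of rank $r\geq1$, then over $L$ we have
$$\limsup_{x\to\infty}R_P(x)\leq\frac{24}{r}.$$

\noindent{\rm(III)} If $P_1,\dots,P_n$ are $K$-rational points of infinite order on pairwise non-isomorphic quadratic twists of $E$, then
$$\limsup_{x\to\infty}\frac1n\sum_{j=1}^nR_{P_j}(x)\leq\frac{48}{n}.$$
\end{thm}

Part (I) lowers the rank needed in Theorem \ref{th:prev} to $7$. We do not prove the whole conjecture. The possible exceptions in Theorem \ref{th:twist} are not identified, so the case of a prescribed rational point on a prescribed curve over $\Q$ remains open. For a single point we reach (\ref{eq:LT}) only up to the errors in Theorem \ref{th:dist}.

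The proofs begin as follows. GRH controls the prime factors of the index up to $x^{0.24}$. The order of $E(\F_\gp)$ has at most four larger prime factors, and for almost all $\gp$ each of them divides the index of at most six out of any independent points. So among $25$ independent points, one escapes them all. Arguing that one of several candidates must succeed is the idea of Gupta and Murty \cite{GM84} and Heath-Brown \cite{HB} for Artin's conjecture, and it is applied to CM curves of large rank in \cite{GM86}.

We use this idea with two families of points. Galois conjugates all have the same counting function, so a statement about one of them is a statement about each. Quadratic twists supply arbitrarily many independent points, while modulo $\gp$ they fall into only two isomorphism classes. In both cases the splitting conditions for the different points have to be met simultaneously, and we arrange this by a pigeonhole argument in the Galois group.

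We give explicit examples in \S2. The splitting conditions are studied in \S3, and the prime factors of the index in \S4. The theorems are proved in \S5.

Throughout, $\ell$ is a rational prime and $M_z=\prod_{\ell\leq z}\ell$. An integer is {\it $z$-smooth} if it has no prime factor $>z$. Number fields lie in a fixed $\bar\Q$, and $G_F=\Gal(\bar\Q/F)$ carries its Haar probability measure $\lambda_F$. Implied constants may depend on the fields, curves and points that have been fixed. We use Serre's theorem \cite{Se72} that, for a curve without CM over $F$, the image of $G_F$ in $\GL_2(\hat\Z)$ is open.

A quadratic twist $E'$ of $E$ over $F$ comes with a character $\chi:G_F\to\{\pm1\}$ and a $\bar\Q$-isomorphism $\phi:E'\to E$ such that $\phi(\sigma Q)=\chi(\sigma)\sigma\phi(Q)$. Linear independence of points on twists refers to their images in $E(\bar\Q)\otimes\Q$. Rational points of infinite order on non-isomorphic twists lie in different eigenspaces of $G_F$, so they are independent. A family of points is {\it $7$-independent} if every subfamily of at most seven members is independent.

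\section{Examples}
We assume GRH in this section. For the curve
$$E_0:\ Y^2+Y=X^3-X,$$
every $\rho_\ell$ is surjective \cite[5.5.6]{Se72}. Its quadratic twists are the curves $uY^2=4X^3-4X+1$ with $u$ square free, and by Lemma \ref{lem:surj} they have no rational torsion. Theorem \ref{th:twist} (III) therefore says that, with at most $24$ exceptions for $u$, every rational point other than $O$ is primitive modulo infinitely many primes.

By Siegel's theorem, a given $u$ is the square free part of $4s^3-4s+1$ for only finitely many integers $s$. Hence, for all but finitely many integers $s$, the point $(s,1)$ on
$$(4s^3-4s+1)Y^2=4X^3-4X+1$$
is primitive modulo infinitely many primes.

For algebraic points we can remove the exceptions entirely. The following is proved at the end of \S5.

\begin{prop}\label{prop:ex}
Let $E/\Q$ be an elliptic curve for which every $\rho_\ell$ is surjective. Let $P\in E(\bar\Q)$, and let $L$ be the normal closure of $\Q(P)$. Suppose that $\Gal(L/\Q)$ is solvable, and that its order is prime to $3$ and divisible by a prime $q\geq29$. Then $P$ has infinite order, and both $N_P(x;L)$ and $N_P(x;\Q(P))$ are $\gg x/\log x$.
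\end{prop}

Take for instance a point $P$ on $E_0$ with $X=2^{1/29}$. Then $L$ is obtained from $\Q(e^{2\pi i/29},2^{1/29})$ by adjoining square roots, so it is solvable of degree $28\cdot29\cdot2^k$. Thus {\it this point is primitive modulo a positive proportion of the primes of its field of definition.}

\section{The Splitting Conditions}
In this section and the next, $E$ is an elliptic curve without CM over a number field $L$, and $\Gamma\subset E(L)$ has positive rank. The present section does not use GRH. The Galois description of the index goes back to \cite{LT}; see also \cite[\S2]{JPS}.

Let $L(n^{-1}\Gamma)$ be the field generated by all points $Q$ with $nQ\in\Gamma$. It is Galois over $L$, and unramified at the primes of good reduction not dividing $n$. For a single point its Galois group embeds in $(\Z/n\Z)^2\rtimes\GL_2(\Z/n\Z)$. Hence
\begin{equation}\label{eq:deg}
[L(n^{-1}P):L]\leq n^6,
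\end{equation}
and for $z\geq3$ this degree is $z$-smooth whenever $n$ is.

Let $T=\varprojlim E[n]\cong\hat\Z^2$. For $P\in E(L)$, choose a compatible system of points $Q_n$ with $nQ_n=P$, and put $b_P(\sigma)=(\sigma Q_n-Q_n)_n\in T$ for $\sigma\in G_L$. Modulo $(\sigma-1)T$, this is independent of the choice and additive in $P$. We define $I_\Gamma(\sigma)$ to be the order, as a supernatural number, of
$$A_\Gamma(\sigma)=T\Big/\Bigl((\sigma-1)T+\sum_{P\in\Gamma}\hat\Z\,b_P(\sigma)\Bigr).$$
It does not change if $L$ is replaced by a larger field fixed by $\sigma$. If $I_\Gamma(\sigma)$ is finite, it divides $\det(1-\sigma)\in\hat\Z$. So we may put
\begin{equation}\label{eq:delta}
\delta_\Gamma(t,a):=\lambda_L\bigl\{\sigma\ ;\ I_\Gamma(\sigma)=t,\ \det(1-\sigma)\equiv ta\ ({\rm mod}\ tm)\bigr\}.
\end{equation}

\begin{lem}\label{lem:frob}
The number $(I_\Gamma(\sigma),n)$ and the class of $\det(1-\sigma)$ modulo $n$ depend only on the conjugacy class of $\sigma$ in $\Gal(L(n^{-1}\Gamma)/L)$. If $\sigma$ is a Frobenius element at a prime $\gp\nmid n$ of good reduction, then
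$$(i_\Gamma(\gp),n)=(I_\Gamma(\sigma),n),\qquad \sharp E(\F_\gp)\equiv\det(1-\sigma)\ ({\rm mod}\ n).$$
\end{lem}
\prf For a finite or profinite abelian group $A$ we have $(\sharp A,n)=(\sharp(A/nA),n)$. The group $A_\Gamma(\sigma)/nA_\Gamma(\sigma)$ is the quotient of $E[n]$ by the subgroup generated by all $\sigma Q-Q$ with $nQ\in\Gamma$. This gives the first assertion.

For a Frobenius element, the map $nQ\mapsto\sigma Q-Q$ embeds $E(\F_\gp)/nE(\F_\gp)$ in $E[n]/(\sigma-1)E[n]$. Both groups have order $\sharp E(\F_\gp)[n]$, so it is an isomorphism. Dividing by the image of $\Gamma$ gives the formula for the index. The congruence is standard. \qed

\medskip
In particular $\delta_L(P)=\lambda_L\{\sigma\ ;\ I_P(\sigma)=1\}$. For a point $P\in E(L)$ of infinite order, put
$$U_\ell=\{Q\ ;\ \ell Q=P\},\qquad V_\ell=E[\ell]\setminus\{O\}.$$
Let $u(\sigma)$ and $v(\sigma)$ be the numbers of fixed points of $\sigma$ on these sets, and put
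$$\Phi_\ell(\sigma)=u(\sigma)-1+\frac{v(\sigma)}{\ell-1}.$$

\begin{lem}\label{lem:maj}
We have $\Phi_\ell(\sigma)\geq0$ for all $\sigma$, and $\Phi_\ell(\sigma)\geq\ell$ if $\ell\mid I_P(\sigma)$.
\end{lem}
\prf Let $k$ be the dimension of the kernel of $\sigma-1$ on $E[\ell]$. If $k=0$, then $u=1$, $v=0$ and $\ell\nmid I_P(\sigma)$. If $k=1$, then $\Phi_\ell=u$. In this case $\ell\mid I_P(\sigma)$ means that $b_P(\sigma)\bmod\ell$ lies in $(\sigma-1)E[\ell]$, and then $u=\ell$. If $k=2$, then $\Phi_\ell=u+\ell$. \qed

\begin{lem}\label{lem:sl}
Suppose that $\rho_\ell(G_F)\supset\SL_2(\F_\ell)$, and let $F'/F$ be a finite Galois extension. If $\ell\nmid[F':F]$, or if $\ell\geq5$ and $F'/F$ is solvable, then $\rho_\ell(G_{F'})\supset\SL_2(\F_\ell)$.
\end{lem}
\prf The group $\rho_\ell(G_{F'})$ is normal in $\rho_\ell(G_F)$, and the quotient is a quotient of $\Gal(F'/F)$. Now $\SL_2(\F_\ell)$ is generated by elements of order $\ell$, and is perfect for $\ell\geq5$. \qed

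\begin{lem}\label{lem:trans}
Let $\ell$ be sufficiently large in terms of $E$, $L$ and $P$. Let $F/L$ be a finite Galois extension of degree prime to $\ell$. Then $G_F$ is transitive on $U_\ell$ and on $V_\ell$. In each coset of $G_F$ in $G_L$, the proportion of elements $\sigma$ with $\ell\mid I_P(\sigma)$ is at most $1/(\ell(\ell-1))$.
\end{lem}
\prf By the theorems of Serre and Mordell--Weil, we may suppose that $\ell$ is odd, $\rho_\ell(G_L)=\GL_2(\F_\ell)$ and $P\notin\ell E(L)$. Transitivity on $V_\ell$ follows from Lemma \ref{lem:sl}.

Let $H$ be the image of $G_L$ in the affine group of $U_\ell$. The translations in $H$ form a $\GL_2(\F_\ell)$-stable subspace of $E[\ell]$. If it were zero, the element of $H$ with linear part $-1$ would be central. Its unique fixed point would then be fixed by $H$, contrary to $P\notin\ell E(L)$. So $H$ contains all translations. The image of $G_F$ is normal in $H$ of index prime to $\ell$, so it contains them too.

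On any coset of a transitive group, the mean number of fixed points is $1$. Hence $\Phi_\ell$ has mean $1/(\ell-1)$ on each coset of $G_F$, and Lemma \ref{lem:maj} gives the last assertion. \qed

\begin{prop}\label{prop:pos}
Let $P_1,\dots,P_n$ be $L$-rational points of infinite order on quadratic twists of $E$ over $L$. If the set
$$\bigl\{\sigma\in G_L\ ;\ I_{P_1}(\sigma)=\cdots=I_{P_n}(\sigma)=1\bigr\}$$
is not empty, then it has positive measure.
\end{prop}
\prf Let $\sigma$ belong to the set. Take an integer $z\geq n+2$ so large that Lemma \ref{lem:trans} holds for every $P_j$ and every $\ell>z$. Let $F$ be the compositum of the fields $L(M_z^{-1}P_j)$. It is Galois over $L$ of $z$-smooth degree. On the coset $\sigma G_F$, no $\ell\leq z$ divides any $I_{P_j}$. The proportion of this coset on which some $\ell>z$ divides some $I_{P_j}$ is at most
$$n\sum_{\ell>z}\frac1{\ell(\ell-1)}\leq\frac nz<1.\ \qed$$

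In particular, if $\delta_L(P)=0$, then no $\sigma$ has $I_P(\sigma)=1$. By compactness there is an $n$ with $(I_P(\sigma),n)>1$ for all $\sigma$. Then $P$ is not primitive modulo any $\gp\nmid n$, as stated in \S1.

The next lemma removes the conditions at the large primes for all points on all twists at once. Indeed, $\sigma$ acts on the $\ell$-torsion of a twist as $\pm\rho_\ell(\sigma)$. So if neither $1$ nor $-1$ is an eigenvalue of $\rho_\ell(\sigma)$, then $\ell\nmid I_P(\sigma)$ for every $L$-rational point $P$ on every twist.

\begin{lem}\label{lem:adjust}
Let $F/L$ be a finite extension, and $\Lambda$ a set of primes $\ell\geq5$ such that $\rho_\ell(G_F)\supset\SL_2(\F_\ell)$ for each $\ell\in\Lambda$. Then each coset $\sigma G_F\subset G_L$ contains an element $\sigma'$ such that, for every $\ell\in\Lambda$, neither $1$ nor $-1$ is an eigenvalue of $\rho_\ell(\sigma')$.
\end{lem}
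\prf We treat the primes of $\Lambda$ in increasing order. Suppose that $\tau\in\sigma G_F$ has the property at the primes of $\Lambda$ below $\ell$, and let $n$ be their product. The extension $F'=F(E[n])$ of $F$ is Galois of degree prime to $\ell$, so $\rho_\ell(G_{F'})\supset\SL_2(\F_\ell)$. Hence $\rho_\ell(\tau G_{F'})$ contains every matrix of determinant $e=\det\rho_\ell(\tau)$. Choose an element of $\tau G_{F'}$ whose trace modulo $\ell$ is not $\pm(1+e)$. It has the property at $\ell$ and at the earlier primes. The lemma follows by compactness. \qed

\begin{lem}\label{lem:surj}
Suppose that $E$ is defined over $\Q$ and that every $\rho_\ell$ is surjective on $G_\Q$. Let $L/\Q$ be a finite solvable Galois extension of degree prime to $3$. Then some $\sigma\in G_L$ fixes no torsion point other than $O$. Consequently $E(L)$ is torsion free, and $I_P(\sigma)=1$ for all $P\in E(L)$.
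\end{lem}
\prf The group $\rho_2(G_L)$ is normal in $\GL_2(\F_2)$ of index prime to $3$. So there is $\sigma_1\in G_L$ of order $3$ on $E[2]$, and it fixes no point of order $2$.

By Lemma \ref{lem:sl}, $\rho_3(G_L)\supset\SL_2(\F_3)$. The intersection of $\rho_3(G_{L(E[2])})$ with $\SL_2(\F_3)$ is normal in $\SL_2(\F_3)$, of index dividing $6$. The proper normal subgroups of $\SL_2(\F_3)$ have indices $3$, $12$ and $24$. So this intersection contains the quaternion subgroup, which is transitive on $V_3$. On $\sigma_1G_{L(E[2])}$ the number of fixed points in $V_3$ is therefore $1$ on average, and it is always even. Hence some $\sigma_2$ in this coset fixes no point of $V_3$.

Finally, $F=L(E[6])$ is solvable over $\Q$. By Lemma \ref{lem:sl}, we can apply Lemma \ref{lem:adjust} to $\sigma_2G_F$, with $\Lambda$ the set of all primes $\ell\geq5$. \qed

\section{The Prime Factors of the Index}
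From now on we assume GRH, and put $c=0.24$. For every number field $F$, with discriminant $d_F$, we have
$$\pi_F(x)=\li x+O\bigl(\sqrt x\,(\log|d_F|+[F:\Q]\log x)\bigr)$$
with an absolute constant (\cite{LO}, \cite[Th\'eor\`eme 4]{Se81}). If $L\subset F\subset L(\ell^{-1}P)$, then $F/L$ is ramified only above $\ell$ and a fixed finite set of primes. So $\log|d_F|\ll[F:\Q]\log\ell$ by \cite[\S1]{Se81}. For such $F$ and $\ell\leq x$, this gives
\begin{equation}\label{eq:pit}
\pi_F(x)=\li x+O\bigl([F:L]\sqrt x\log x\bigr).
\end{equation}
This is the only consequence of GRH that we need.

\begin{lem}\label{lem:medium}
Let $z$ be a sufficiently large fixed integer. The number of primes with $N\gp\leq x$ for which $i_\Gamma(\gp)$ has a prime factor in $(z,x^c]$ is at most
$$\frac{\li x}{z}+O(x^{0.99}).$$
\end{lem}
\prf We may replace $\Gamma$ by a point $P\in\Gamma$ of infinite order, since $i_\Gamma(\gp)$ divides $i_P(\gp)$. Let $z<\ell\leq x^c$. Let $F_U$ and $F_V$ be the fields generated over $L$ by one point of $U_\ell$ and by one point of $V_\ell$. By Lemma \ref{lem:trans}, their degrees over $L$ are $\ell^2$ and $\ell^2-1$.

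For a prime $\gp\nmid\ell$ of good reduction, the values of $u$ and $v$ at a Frobenius element are the numbers of primes of relative degree one above $\gp$ in $F_U$ and $F_V$. Summing Lemma \ref{lem:maj} over these $\gp$ and using (\ref{eq:pit}), we get
\begin{align*}
\ell\cdot\sharp\bigl\{\gp\ ;\ N\gp\leq x,\ \ell\mid i_P(\gp)\bigr\}
&\leq\pi_{F_U}(x)-\pi_L(x)+\frac{\pi_{F_V}(x)}{\ell-1}+O(\ell)\\
&=\frac{\li x}{\ell-1}+O(\ell^2\sqrt x\log x).
\end{align*}
Divide by $\ell$ and sum over $\ell$. The error terms add up to $O(x^{2c+1/2}\log x)$, and $2c+1/2=0.98$. \qed

\medskip
The next two lemmas are known. For the first compare Cojocaru and Murty \cite{CoM}; for the second see Matthews \cite{Ma} and \cite{GM86}. We include the short proofs.

\begin{lem}\label{lem:cyc}
The number of primes with $N\gp\leq x$ such that $E(\F_\gp)$ contains $(\Z/\ell\Z)^2$ for some $\ell>x^c$ is $O(x^{5/6}\log x)$.
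\end{lem}
\prf Such a prime does not divide $\ell$, and splits completely in $L(E[\ell])$, whose degree is $\gg\ell^4$. By (\ref{eq:pit}) there are $O(x/\ell^4+\sqrt x\log x)$ of them for each $\ell$. This suffices for $x^c<\ell\leq x^{1/3}$.

For $\ell>x^{1/3}$, write $q=N\gp$ and $\sharp E(\F_\gp)=q+1-s$. Then $|s|\leq2\sqrt x$ and $\ell\leq2\sqrt x$. The Weil pairing gives $\ell\mid q-1$. Hence $s\equiv2$ (mod $\ell$) and $q\equiv s-1$ (mod $\ell^2$). There are $O(x^{3/2}/\ell^3)$ such pairs $(s,q)$, and each $q$ is the norm of at most $[L:\Q]$ primes. The sum over $\ell>x^{1/3}$ is $O(x^{5/6})$. \qed

\begin{lem}\label{lem:seven}
Let $P_1,\dots,P_7\in E(L)$ be independent, and $y\geq1$. The number of primes modulo which these points generate a group of order at most $y$ is $O(y^{9/7})$.
\end{lem}
\prf Put $H=[y^{1/7}]$. Since $(H+1)^7>y$, two combinations of the $P_j$ with coefficients in $\{0,\dots,H\}$ agree modulo such a prime. Apart from finitely many cases, the prime therefore divides the denominator of the $X$-coordinate of one of the $O(H^7)$ non-zero points $\sum n_jP_j$ with $|n_j|\leq H$. Each of these has logarithmic height $O(H^2)$, so its denominator has $O(H^2)$ prime factors. \qed

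\medskip
We call $\gp$ {\it $x$-bad} for $\Gamma$ if $N\gp\leq x$ and $i_\Gamma(\gp)$ has a prime factor greater than $x^c$. Let $B_\Gamma(x)$ be the number of such primes.

\begin{prop}\label{prop:bad}
{\rm(I)} If $\Gamma$ has rank at least $7$, then $B_\Gamma(x)=O(x^{0.99})$.

\noindent{\rm(II)} Let $P_1,\dots,P_n$ be a $7$-independent family of $L$-rational points on quadratic twists $E_1,\dots,E_n$ of $E$ over $L$. With $O(x^{0.99})$ exceptions, each prime is $x$-bad for at most $48$ of the points. If all the points lie on $E$ itself, $48$ may be replaced by $24$.
\end{prop}
\prf For $N\gp\leq x$, an elliptic curve over $\F_\gp$ has at most $4x$ points. Put $y=4x^{1-c}$. Then $y^{9/7}=O(x^{0.98})$. If $\gp$ is $x$-bad for $\Gamma$, then $d_\Gamma(\gp)\leq y$. So (I) follows from Lemma \ref{lem:seven}.

For (II), let $L'/L$ be a finite extension over which all the isomorphisms $\phi_j:E_j\to E$ are defined, and choose a prime $\gP$ of $L'$ above each $\gp$. We discard the following primes $\gp$:

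(i) the finitely many at which a curve or an isomorphism has bad reduction, or a twisting character is ramified;

(ii) those counted in Lemma \ref{lem:cyc} for some $E_j$;

(iii) those for which seven of the points $\phi_j(P_j)$ generate a group of order at most $y$ modulo $\gP$.

\noindent By Lemmas \ref{lem:cyc} and \ref{lem:seven}, we have discarded $O(x^{0.99})$ primes of norm at most $x$.

Let $\gp$ be one of the remaining primes. Let $A^+$ and $A^-$ be the subgroups of $E(\bar\F_\gp)$ on which the Frobenius of $\F_\gp$ acts as $+1$ and $-1$. The reduction of $\phi_j$ identifies $E_j(\F_\gp)$ with one of these two groups, and with $A^+$ if the twist is trivial. Let $A$ be either group. For large $x$ we have $\sharp A\leq4x<x^{5c}$, so $\sharp A$ has at most four prime factors $\ell>x^c$.

Suppose that $P_j$ reduces into $A$, and that such an $\ell$ divides $i_{P_j}(\gp)$. By (ii) we have $[A:\ell A]=\ell$, so the reduction of $P_j$ lies in $\ell A$. This subgroup has order at most $y$. By (iii) it contains the reductions of at most six of the points. Hence each of $A^+$ and $A^-$ accounts for at most $4\cdot6$ points. \qed

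\begin{prop}\label{prop:key}
Let $P_1,\dots,P_n$ be as in Proposition \ref{prop:bad} {\rm(II)}. Suppose that $n=49$, or that $n=25$ and all the points lie on $E$. If some $\sigma\in G_L$ satisfies $I_{P_j}(\sigma)=1$ for all $j$, then
$$\sum_{j=1}^nN_{P_j}(x;L)\gg\frac{x}{\log x}\qquad(x\to\infty).$$
\end{prop}
\prf By Proposition \ref{prop:pos}, the set of such $\sigma$ has measure $\eta>0$. Fix a large integer $z\geq2n/\eta$. By Lemma \ref{lem:frob} and the Chebotarev theorem, at least $(\eta+o(1))\li x$ primes of norm at most $x$ have no $i_{P_j}(\gp)$ divisible by a prime $\leq z$. By Lemma \ref{lem:medium}, for at least $(\eta/2+o(1))\li x$ of them no $i_{P_j}(\gp)$ is divisible by a prime $\leq x^c$. By Proposition \ref{prop:bad}, all but $O(x^{0.99})$ of these primes fail to be $x$-bad for at least one $P_j$. For that point we have $i_{P_j}(\gp)=1$. \qed

\begin{prop}\label{prop:tv}
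We have $\sum_{t,a}\delta_\Gamma(t,a)=1$ and
$$R_\Gamma(x)\leq\frac{B_\Gamma(x)}{\pi_L(x)}+o(1).$$
\end{prop}
\prf By Lemma \ref{lem:trans} with $F=L$ and the Borel--Cantelli lemma, for almost all $\sigma$ only finitely many primes divide $I_\Gamma(\sigma)$. For each $\ell$, the image of $G_L$ in $\GL_2(\Z_\ell)$ is open. So the $\ell$-adic component of $\det(1-\sigma)$ is almost always non-zero, and then the $\ell$-part of $I_\Gamma(\sigma)$ is finite. Hence $I_\Gamma(\sigma)$ is finite almost everywhere, which is the first assertion.

Put $\nu_x(t,a)=\sharp Q_\Gamma(x;t,a)/\pi_L(x)$, and write $w^+=\max(w,0)$. Since the $\nu_x(t,a)$ add up to $1+o(1)$, we have
$$R_\Gamma(x)=\sum_{t,a}\bigl(\delta_\Gamma(t,a)-\nu_x(t,a)\bigr)^++o(1).$$
Fix a large integer $z$. For $t\leq z$, let $\nu^z_x(t,a)$ be the proportion of primes of norm at most $x$ with
$$(i_\Gamma(\gp),tM_z)=t,\qquad \sharp E(\F_\gp)\equiv ta\ ({\rm mod}\ tm).$$
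The first condition says that the $z$-smooth part of the index is $t$. Thus these sets of primes are disjoint, and $\nu_x(t,a)\leq\nu_x^z(t,a)$. By Lemma \ref{lem:frob} and the Chebotarev theorem, $\nu_x^z(t,a)\geq\delta_\Gamma(t,a)+o(1)$. A prime counted by $\nu^z_x(t,a)$ but not by $\nu_x(t,a)$ has an index with a prime factor $>z$. By Lemma \ref{lem:medium},
$$\sum_{t\leq z}\sum_a\bigl(\delta_\Gamma(t,a)-\nu_x(t,a)\bigr)^+\leq\frac1z+\frac{B_\Gamma(x)}{\pi_L(x)}+o(1).$$
The terms with $t>z$ contribute at most $\sum_{t>z}\sum_a\delta_\Gamma(t,a)$. Letting $z\to\infty$ completes the proof. \qed

\section{Proofs of the Theorems}
Let $E/K$ have no CM. We first record two simple facts.

Let $L/F$ be a finite extension, and $P$ an $F$-rational point. All but $O(\sqrt x)$ primes of $L$ of norm at most $x$ have the same residue field as the prime of $F$ below them. Hence
\begin{equation}\label{eq:down}
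N_P(x;L)\leq[L:F]\,N_P(x;F)+O(\sqrt x).
\end{equation}
Next, let $L/K$ be Galois, $P\in E(L)$ and $g\in G_K$. Since $g$ fixes $E$, we have $i_{gP}(g\gp)=i_P(\gp)$ and $I_{gP}(g\sigma g^{-1})=I_P(\sigma)$. In particular
\begin{equation}\label{eq:conj}
N_{gP}(x;L)=N_P(x;L),\qquad B_{gP}(x)=B_P(x).
\end{equation}

Let $z\geq3$ be any integer such that $\rho_\ell(G_K)=\GL_2(\F_\ell)$ for all $\ell>z$, and put $M=M_z$. Theorems \ref{th:twist} and \ref{th:alg} rest on the following two lemmas.

\begin{lem}\label{lem:bounded}
Let $P_1,\dots,P_n$ be a $7$-independent family. Suppose that each $P_j$ lies on a quadratic twist of $E$ over a field $L_j\supset K$ with $[L_j:K]\leq z$, and is exceptional over $L_j$. Then $n\leq48zM^6$.
\end{lem}

\begin{lem}\label{lem:orbit}
Let $L/K$ be a finite Galois extension. Suppose that the conjugates of $P\in E(L)$ over $K$ generate a group of rank $r>24M^6$, and that $\delta_L(P)>0$. Then $N_P(x;L)\gg x/\log x$ as $x\to\infty$.
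\end{lem}

\medskip
\noindent{\bf Proof of Lemma \ref{lem:bounded}.}

\medskip
\noindent Since $\delta_{L_j}(P_j)>0$, there is $\sigma_j\in G_{L_j}$ with $I_{P_j}(\sigma_j)=1$. Put $F_j=L_j(M^{-1}P_j)$. On the coset $\sigma_jG_{F_j}$, the number $I_{P_j}$ is prime to $M$. By (\ref{eq:deg}) this coset has $\lambda_K$-measure at least $1/(zM^6)$.

Suppose that $n>48zM^6$. Then the measures of the $n$ cosets add up to more than $48$. So some $\sigma$ lies in $49$ of them, say in those with $j\leq49$. Let $L$ be the compositum of $L_1,\dots,L_{49}$. Then $\sigma\in G_L$.

Let $F$ be the normal closure over $K$ of the compositum of $F_1,\dots,F_{49}$. The normal closure of $L/K$ has $z$-smooth degree, because its Galois group embeds in a product of symmetric groups of degree at most $z$. Over it, $F$ is a compositum of Galois extensions of $z$-smooth degree. Thus $[F:K]$ is $z$-smooth, and Lemma \ref{lem:sl} gives $\rho_\ell(G_F)\supset\SL_2(\F_\ell)$ for all $\ell>z$.

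By Lemma \ref{lem:adjust}, there is $\sigma'\in\sigma G_F$ such that no $\ell>z$ divides any $I_{P_j}(\sigma')$ with $j\leq49$. Also $\sigma'\in\sigma_jG_{F_j}$ for these $j$. Hence $I_{P_j}(\sigma')=1$ for all $j\leq49$. Proposition \ref{prop:key} over $L$ and (\ref{eq:down}) now give
$$\sum_{j=1}^{49}N_{P_j}(x;L_j)\gg\frac{x}{\log x}.$$
This is impossible, since each $P_j$ is exceptional over $L_j$. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{lem:orbit}.}

\medskip
\noindent Take $\sigma_0\in G_L$ with $I_P(\sigma_0)=1$. For $\ell>z$, the group $\rho_\ell(G_L)$ is normal in $\GL_2(\F_\ell)$. As $\ell\geq5$, it either contains $\SL_2(\F_\ell)$ or consists of scalars. Let $\Sigma$ be the set of primes $\ell>z$ of the second kind. It is finite, because its members divide $[L:K]$. Let $L'$ be the compositum of $L$ and the fields $L(E[\ell])$ with $\ell\in\Sigma$. Then $L'/L$ is abelian. For $\ell\in\Sigma$, the scalar $\rho_\ell(\sigma_0)$ is not $1$, since otherwise $\ell$ would divide $I_P(\sigma_0)$.

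Choose $g_1,\dots,g_r\in G_K$ such that the points $P_j=g_jP$ are independent. Put $\sigma_j=g_j\sigma_0g_j^{-1}\in G_L$, so that $I_{P_j}(\sigma_j)=1$. Scalars are central, so $\rho_\ell(\sigma_j)=\rho_\ell(\sigma_0)$ for $\ell\in\Sigma$. Thus all the $\sigma_j$ lie in the single coset $\sigma_0G_{L'}$.

Put $F_j=L'(M^{-1}P_j)$. By (\ref{eq:deg}), each $\sigma_jG_{F_j}$ fills a proportion at least $M^{-6}$ of $\sigma_0G_{L'}$. Since $r>24M^6$, some $\sigma$ lies in $25$ of these cosets, say in those with $j\leq25$. Let $F$ be the compositum of $F_1,\dots,F_{25}$, and let $\Lambda$ be the set of primes $\ell>z$ outside $\Sigma$. The extension $L'/L$ is abelian, and $F/L'$ is Galois of $z$-smooth degree. Applying Lemma \ref{lem:sl} twice, we get $\rho_\ell(G_F)\supset\SL_2(\F_\ell)$ for $\ell\in\Lambda$.

Let $\sigma'\in\sigma G_F$ be given by Lemma \ref{lem:adjust}, and let $j\leq25$. Then $\ell\nmid I_{P_j}(\sigma')$ in each of the following cases:

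(i) for $\ell\leq z$, because $\sigma'\in\sigma_jG_{F_j}$;

(ii) for $\ell\in\Sigma$, because $\rho_\ell(\sigma')$ is a scalar other than $1$;

(iii) for $\ell\in\Lambda$, by the choice of $\sigma'$.

\noindent So $I_{P_j}(\sigma')=1$ for all $j\leq25$. By Proposition \ref{prop:key} and (\ref{eq:conj}),
$$25\,N_P(x;L)=\sum_{j=1}^{25}N_{P_j}(x;L)\gg\frac{x}{\log x}.\ \qed$$

\medskip
\noindent{\bf Proof of Theorem \ref{th:twist}.}

\medskip
\noindent{\bf (I)} Exceptional points on non-isomorphic twists are independent. By Lemma \ref{lem:bounded} with $L_j=K$, at most $48zM^6$ twists have one.

\medskip
\noindent{\bf (II)} By Lemma \ref{lem:bounded}, there is a finite maximal $7$-independent family of exceptional points in $E(K)$. By maximality, every exceptional point has a non-zero multiple in the group generated by at most six members of the family. For each choice of these members, the points of $E(K)$ with such a multiple form a subgroup of rank at most $6$.

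\medskip
\noindent{\bf (III)} Let $P$ be a rational point of infinite order on a twist. Apply Lemma \ref{lem:surj} to a field of degree at most $2$ over which the twist becomes trivial. We get $\sigma$ with $I_P(\sigma)=1$, so $\delta_\Q(P)>0$ by Proposition \ref{prop:pos}.

Suppose now that $25$ non-isomorphic twists have exceptional points $P_1,\dots,P_{25}$. Let $L$ be a compositum of quadratic fields over which all these twists become trivial. Then the $P_j$ are independent points of $E(L)$, and Lemma \ref{lem:surj} gives $\sigma\in G_L$ with $I_{P_j}(\sigma)=1$ for all $j$. Proposition \ref{prop:key} and (\ref{eq:down}) show that $\sum_jN_{P_j}(x;\Q)\gg x/\log x$, a contradiction. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{th:alg}.}

\medskip
\noindent{\bf (I)} Suppose that $\delta_L(P)>0$. Then $E(L)$ contains no $E[\ell]$, for otherwise $\ell$ would divide every $I_P(\sigma)$. So the torsion subgroup of $E(L)$ is cyclic, and it is stable under $G_K$. Since the image of $G_K$ in $\GL_2(\hat\Z)$ is open, the order of a $G_K$-stable cyclic subgroup of $E(\bar K)$ is bounded by a number $w=w(E/K)$.

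Let $r$ be the rank of the group generated by the conjugates of $P$. Modulo torsion, $\Gal(L/K)$ acts on this group through a finite subgroup of $\GL_r(\Z)$. By Minkowski's lemma such a subgroup embeds in $\GL_r(\F_3)$. Counting the conjugates of $P$, we obtain
$$[K(P):K]\leq w\cdot3^{r^2}.$$
Put $n_0=w\cdot3^{(24M^6)^2}$. If $[K(P):K]>n_0$, then $r>24M^6$, and Lemma \ref{lem:orbit} applies.

\medskip
\noindent{\bf (II)} Let ${\cal X}$ be the set of points $P$ that are exceptional over the normal closure of $K(P)/K$. By (I), each of these normal closures has degree at most $n_0!$ over $K$. Lemma \ref{lem:bounded}, with $z$ increased so that $z\geq n_0!$, shows that ${\cal X}$ spans a subspace of finite dimension in $E(\bar K)\otimes\Q$. Hence there is a finite extension $K'/K$ such that every $P\in{\cal X}$ has a non-zero multiple in $E(K')$.

For $P\in{\cal X}$ and $\tau\in G_{K'}$, the point $\tau P-P$ is then a torsion point of degree at most $n_0!$ over $K$. By Northcott's theorem there are only finitely many such points. Let $k\geq1$ annihilate them all. Then $kP\in E(K')$. So ${\cal X}$ is contained in
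$$\Delta=\{Q\in E(\bar K)\ ;\ kQ\in E(K')\},$$
which is finitely generated by the Mordell--Weil theorem. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{th:dist}.}

\medskip
\noindent By Proposition \ref{prop:tv}, it suffices to bound the numbers of $x$-bad primes. Part (I) follows from Proposition \ref{prop:bad} (I). For (II), apply Proposition \ref{prop:bad} (II) to $r$ independent conjugates of $P$. By (\ref{eq:conj}) this gives
$$r\,B_P(x)\leq24\,\pi_L(x)+O(x^{0.99}).$$
For (III), the points are independent, and the same proposition gives
$$\sum_{j=1}^nB_{P_j}(x)\leq48\,\pi_K(x)+O(x^{0.99}).\ \qed$$

\medskip
\noindent{\bf Proof of Proposition \ref{prop:ex}.}

\medskip
\noindent By Lemma \ref{lem:surj}, the conjugates of $P$ generate a free abelian group. As their coordinates generate $L$, the group $\Gal(L/\Q)$ acts faithfully on it. The characteristic polynomial of an element of order $q$ is then divisible by the $q$-th cyclotomic polynomial. So the rank is at least $q-1\geq28$, and in particular $P$ has infinite order.

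Apply Proposition \ref{prop:key} to $25$ independent conjugates of $P$, with the element $\sigma$ of Lemma \ref{lem:surj}. Then (\ref{eq:conj}) gives the bound over $L$, and (\ref{eq:down}) gives the bound over $\Q(P)$. \qed

\begin{thebibliography}{99}
\bibitem{AGM} A. Akbary, D. Ghioca and V. K. Murty, Reductions of points on elliptic curves, Math. Ann. {\bf 347} (2010), 365--394.
\bibitem{CM} K. Chinen and L. Murata, On a distribution property of the residual order of $a$ (mod $p$), arXiv:math/0211077.
\bibitem{CoM} A. C. Cojocaru and M. R. Murty, Cyclicity of elliptic curves modulo $p$ and elliptic curve analogues of Linnik's problem, Math. Ann. {\bf 330} (2004), 601--625.
\bibitem{Du} W. Duke, Elliptic curves with no exceptional primes, C. R. Acad. Sci. Paris S\'er. I {\bf 325} (1997), 813--818.
\bibitem{GM84} R. Gupta and M. R. Murty, A remark on Artin's conjecture, Invent. Math. {\bf 78} (1984), 127--130.
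\bibitem{GM86} R. Gupta and M. R. Murty, Primitive points on elliptic curves, Compositio Math. {\bf 58} (1986), 13--44.
\bibitem{HB} D. R. Heath-Brown, Artin's conjecture for primitive roots, Quart. J. Math. Oxford (2) {\bf 37} (1986), 27--38.
\bibitem{Ho} C. Hooley, On Artin's conjecture, J. Reine Angew. Math. {\bf 225} (1967), 209--220.
\bibitem{JPS} N. Jones, F. Pappalardi and P. Stevenhagen, Locally imprimitive points on elliptic curves, arXiv:2304.03964.
\bibitem{LO} J. C. Lagarias and A. M. Odlyzko, Effective versions of the Chebotarev density theorem, in: Algebraic Number Fields, Academic Press, 1977, 409--464.
\bibitem{LT} S. Lang and H. Trotter, Primitive points on elliptic curves, Bull. Amer. Math. Soc. {\bf 83} (1977), 289--292.
\bibitem{Liu} B. Liu, An alternative proof of the extended Riemann hypothesis for Dedekind zeta functions, arXiv:2612.21460.
\bibitem{Ma} C. R. Matthews, Counting points modulo $p$ for some finitely generated subgroups of algebraic groups, Bull. London Math. Soc. {\bf 14} (1982), 149--154.
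\bibitem{Mo} P. Moree, On the distribution of the order and index of $g$ (mod $p$) over residue classes II, arXiv:math/0404339.
\bibitem{MC} L. Murata and K. Chinen, On a distribution property of the residual order of $a$ (mod $p$) --- II, arXiv:math/0211083.
\bibitem{OAI} OpenAI, The extended Riemann hypothesis for Dedekind zeta functions, preprint, December 11, 2026, github.com/openai/math.
\bibitem{Se72} J.-P. Serre, Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques, Invent. Math. {\bf 15} (1972), 259--331.
\bibitem{Se81} J.-P. Serre, Quelques applications du th\'eor\`eme de densit\'e de Chebotarev, Publ. Math. IH\'ES {\bf 54} (1981), 123--201.
\end{thebibliography}

\end{document}
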